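\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\eps}{\varepsilon}

\title{\bf On the Hasse principle for almost all\\ equations $ax^2+by^4+cz^4=n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
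Let $a,b,c$ be fixed non-zero integers and let $f=ax^2+by^4+cz^4$. For $n\neq0$, the equation $f=nw^4$ defines a del Pezzo surface of degree $2$. Using an oscillating variant of Hooley's Delta function and a fourth moment bound for quartic Weyl sums over sparse sets of moduli, we prove unconditionally that the Hasse principle holds for $100\%$ of these surfaces, and that almost all the locally soluble ones are unirational. When $f$ is indefinite, we also prove the integral Hasse principle for $100\%$ of the equations $f=n$. In particular, almost every integer $n\not\equiv3,4,5,6,10,11 \pmod{16}$ is of the form $y^4+z^4-x^2$.
\end{abstract}

\tableofcontents

\section{Introduction and results}

Throughout, $a,b,c$ are fixed non-zero integers and
$$f(x,y,z):=ax^2+by^4+cz^4 .$$
For a place $v$ of $\Q$, we put $O_v:=\Z$ if $v=\infty$ and $O_v:=\Z[1/v]$ otherwise. We write $\mathcal A_v$ for the set of integers $n$ such that
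\begin{equation}\label{main}
f(x,y,z)=n
\end{equation}
is soluble in $\R$ and in $\Z_p$ for every prime $p\ne v$. With $\mu_p$ the Haar probability measure on $\Z_p$, we set
$$\mathfrak d_v:=\prod_{p\neq v}\mu_p\big(f(\Z_p^3)\big).$$
We study the solubility of \eqref{main} in $O_v$ under the following hypothesis:
$$\text{(H)}\qquad f\text{ has a non-trivial zero in }\Q_v^3 .$$
It holds for every large prime $v$. It holds for $v=\infty$ exactly when $a,b,c$ do not all have the same sign.

\begin{theorem}\label{thm1}
Let $v$ be a place satisfying {\rm(H)} and let $N\ge1$. For all but $o(X)$ of the integers $n\in\mathcal A_v$ with $|n|\le X$, equation \eqref{main} has at least $N$ solutions in $O_v^3$ with $xyz\ne0$. Moreover $\mathfrak d_v>0$, and $\mathcal A_v$ has density $\mathfrak d_v$ on each half-line contained in $f(\R^3)$.
\end{theorem}

For $n\ne0$, let $S_n\subset\PP(2,1,1,1)$ be the del Pezzo surface of degree $2$ given by $f(x,y,z)=nw^4$. The next statement needs no condition on $a,b,c$.

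\begin{theorem}\label{thm2}
There are $\gg X$ integers $0<|n|\le X$ for which $S_n$ has points in every completion of $\Q$. For all but $o(X)$ of them, $S_n$ has a rational point and is unirational over $\Q$.
\end{theorem}

\begin{remark}
Exceptions do occur. Kresch and Tschinkel \cite{KT} found Brauer--Manin obstructions on diagonal del Pezzo surfaces of degree $2$, and Shaw \cite{Sh} counted such obstructions. Alessandr\`\i{} and He \cite{AH} showed that $y^4+z^4-x^2=p^2$ violates the integral Hasse principle for every prime $p\equiv3\pmod 8$. They record the solubility of $y^4+z^4-x^2=n$ as an open problem. Theorem \ref{thm1} decides it outside a set of density zero. We obtain no explicit rate for the terms $o(X)$.
\end{remark}

Statistical forms of the Hasse principle are known for Fano hypersurfaces \cite{BLS,BZ} and for conic bundles \cite{FS}, when all coefficients vary. Here only $n$ varies, and the problem is critical because $\frac12+\frac14+\frac14=1$. We follow the variance method which Ghosh and Sarnak \cite{GS} used for Markoff surfaces. Wang \cite{W}, building on work of Diaconu, applied it to sums of three cubes under conjectures on $L$-functions. The method requires us to count the solutions of $f(\bx_1)=f(\bx_2)$. Hooley \cite{Ho} bounded counts of this kind by means of his function $\Delta$, and his bounds were sharpened by Robert \cite{R} and by La Bret\`eche and Tenenbaum \cite{BT2}. These bounds lose an unbounded factor, whereas we cannot afford to lose even a constant.

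The equation $f(\bx_1)=f(\bx_2)$ asks for divisors close to $\sqrt{|m|}$ of the values $m$ of a quaternary quartic form. As in the treatment of central divisors by La Bret\`eche and Tenenbaum \cite{BT1} and by Lartaux \cite{Lar}, we separate two cases according to the number of prime factors of $m$, and we use a Delta function with oscillating weights. If $m$ has many prime factors, Proposition \ref{nabla} lets us move the divisors below $\sqrt{|m|}$. Otherwise, one of the two complementary divisors lies in a sparse set.

In \cite{BT1,Lar} the form is binary, and lattice point counting supplies the level of distribution. We replace it by Proposition \ref{fourth}. As in Vaughan \cite{V2} and Matom\"aki and Radziwi\l\l{} \cite{MR}, we extract prime factors from one variable. Only primes below a small power of the logarithm can be extracted at acceptable cost, while character sums are known to cancel only over primes beyond a large power of it. An inequality between box norms (Lemma \ref{box}) links the two ranges.

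Theorem \ref{thm1} applies with $v=\infty$ to $x^2+y^4-z^4$ and to $y^4+z^4-x^2$, for example. The local conditions for the latter are worked out in Section \ref{example}.

\section{Background}

Let $P$ be large, $\cL:=\log P$ and $\cL_2:=\log\cL$. We write $e(\alpha)=\exp(2\pi i\alpha)$, and $\omega(n;t)$ for the number of primes $p\le t$ dividing $n$. Arithmetic functions of a negative integer are evaluated at its absolute value. Implied constants may depend on $a,b,c,\eps$ and on all data described as fixed.

\subsection{Congruences and local densities}

\begin{lemma}\label{cong}
Let $a_1\ne0$, $a_0$ and $r\ge1$ be integers. The number of $t\in[1,T]$ with $r\mid a_1t^4+a_0$ is $\ll1+T\{(a_1,r)/r\}^{1/10}$, with an absolute constant.
\end{lemma}

\begin{proof}
Given five solutions $t_i$, the determinant with rows $(1,t_i,t_i^2,t_i^3,a_1t_i^4+a_0)$ is divisible by $r$. It equals $a_1\prod_{i<j}(t_j-t_i)$. So an interval shorter than $\{r/(a_1,r)\}^{1/10}$ contains at most four solutions.
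\end{proof}

Write $q=q_1q_2$, where $q_1$ is the product of the primes $p\,\|\,q$, and put $\kappa(q):=q_1^{-1/2}q_2^{-1/4}$. Since $q_2$ is squarefull,
\begin{equation}\label{kappa}
\sum_q\kappa(q)^2q^{-\eps}<\infty,\qquad\sum_q\kappa(q)^4q^{1/3}<\infty .
\end{equation}
For fixed $a_1\ne0$, $M$, $t_0$ and for $(h,q)=1$, the estimates of Weil and Hua (see \cite[Chapter 7]{V1}) give
\begin{equation}\label{hua}
\sum_{t\bmod q}e\big(a_1h(Mt+t_0)^4/q\big)\ll q^{1+\eps}\kappa(q).
\end{equation}
If $\psi$ is a character modulo $d$ and $h/d$ has reduced denominator $q$, then
\begin{equation}\label{gauss}
\frac1{\varphi(d)}\sum_{u\bmod d}\psi(u)e(hu^4/d)\ll q^{-1/2+\eps}.
\end{equation}
Indeed, the left side vanishes unless $\psi$ is induced by a character modulo $q$. In that case it is $\varphi(q)^{-1}$ times a sum of $O(4^{\omega(q)})$ Gauss sums modulo $q$.

From now on $Q:=R!$, where $R$ is a large integer. Let $Q'$ be the part of $Q$ prime to $v$, with $Q'=Q$ if $v=\infty$. We regard
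$$s_Q(n):=Q'^{-2}\,\#\{\bx\bmod Q':\ f(\bx)\equiv n\bmod Q'\}$$
as a function on $\prod_{p\ne v}\Z_p$, which carries its Haar probability measure.

\begin{lemma}\label{local}
For every place $v$, the integrals $\int s_Q^2$ are bounded, and
$$\lim_{R\to\infty}{\rm meas}\{s_Q>0\}=\lim_{\eps\to0}\liminf_{R\to\infty}{\rm meas}\{s_Q\ge\eps\}=\mathfrak d_v>0 .$$
\end{lemma}

\begin{proof}
By compactness, the sets $\{s_Q>0\}$ decrease to $\mathcal K:=\prod_{p\ne v}f(\Z_p^3)$. Parseval's formula gives $\int s_Q^2=\sum_{q\mid Q'}\mathfrak a(q)$, where
$$\mathfrak a(q):=\sum_{\substack{h\bmod q\\(h,q)=1}}\Big|q^{-3}\sum_{\bx\bmod q}e\big(hf(\bx)/q\big)\Big|^2\ll q^\eps\kappa(q)^4$$
by \eqref{hua} and the bound for quadratic Gauss sums. Hence $s_Q$ converges in $L^2$ to a function $s$ of mean $1$, supported on $\mathcal K$. In particular $\mathfrak d_v>0$.

It remains to see that $s>0$ almost everywhere on $\mathcal K$. For each $T$ we have $s=s^{(T)}\prod_{p\le T,\,p\ne v}\sigma_p$. Here $\sigma_p$ is the density of the image under $f$ of the Haar measure of $\Z_p^3$, and $\int(s^{(T)}-1)^2\le\sum_{q>T}\mathfrak a(q)$. As $f$ is a submersion away from the origin, $\sigma_p>0$ almost everywhere on $f(\Z_p^3)$. The measure of $\{s^{(T)}=0\}$ tends to $0$ as $T\to\infty$, and the claim follows.
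\end{proof}

\subsection{Values of diagonal quartic forms}

Let $H(\bt)=a_1t_1^4+\dots+a_4t_4^4$ be a fixed form with non-zero integer coefficients, and let $P^{1/2}\le T\le P^2$. The first lemma follows from \cite[Theorem 10]{HB} and the description of the $48$ lines on the surface $H=0$.

\begin{lemma}\label{paucity}
All but $O(T^{9/5})$ of the integer zeros of $H$ in $[1,T]^4$ satisfy $a_1t_1^4+a_it_i^4=0$ for some $i\in\{2,3,4\}$. In particular, there are $O(T^2)$ zeros.
\end{lemma}

For a set of primes $\cS$, let $\tau_\cS$ be the multiplicative function which agrees with $\tau$ on prime powers, except that $\tau_\cS(p)=1$ for $p\in\cS$. The next proof uses a device of Landreau \cite{Lan}.

\begin{lemma}\label{moments}
Let $s\ge1$, $a_1\ne0$ and $|a_1|T^4+|a_0|\le T^{20}$. Then
$$\sum_{\substack{t\le T\\a_1t^4+a_0\ne0}}\tau_\cS(a_1t^4+a_0)^s\ll T\prod_{\substack{p\le T\\p\notin\cS\text{ or }p\mid a_0}}\Big(1+\frac1p\Big)^{C(s)} .$$
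The exponent $C(s)$ depends only on $s$, and the implied constant only on $s$ and $\Omega(a_1)$.
\end{lemma}

\begin{proof}
Let $1\le m\le T^{20}$. At most $40$ prime powers $p^\nu\,\|\,m$ exceed $T^{1/2}$. Replace each by the largest power $p^{\nu'}\le T^{1/2}$. As $\nu<40(\nu'+1)$, this changes $\tau_\cS(m)$ by a bounded factor. Then delete the primes of $\cS$ which occur to the first power. What is left is a product of at most $41$ coprime integers not exceeding $T$. Thus $\tau_\cS(m)^s\ll\sum\tau(r)^{41s}$, summed over the divisors $r\le T$ of $m$ for which no $p\in\cS$ satisfies $p\,\|\,r$.

At most $2T\varrho(r)$ integers $t\le T$ have $r\mid a_1t^4+a_0$, where the multiplicative function $\varrho(r)$ is the proportion of solutions modulo $r$. By Lemma \ref{cong}, the primes dividing $2a_1$ contribute a bounded factor to the resulting Euler product. For the other primes, $\varrho(p^\nu)\ll\min(p^{-1},p^{-\nu/10})$, so the Euler factor is $1+O_s(1/p)$. If moreover $p\in\cS$ and $p\nmid a_0$, then $\varrho(p^\nu)\le4p^{-\nu}$ and the factor is $1+O_s(p^{-2})$.
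\end{proof}

Fix a large constant $p_0$ and a number $\eps>0$. Put $P_0:=\exp(\cL/\cL_2^2)$ and
$$m^\flat:=\prod_{p_0<p\le P_0,\ p\|m}p\qquad(m\ne0).$$
We call $m$ \emph{ordinary} if $m^\flat\le P^{1/100}$ and $\tau(m/m^\flat)\le\cL^\eps$.

\begin{lemma}\label{transfer}
Let $\bt$ run over the integer points of $[1,T]^4$ with $H(\bt)\neq0$.
\begin{itemize}
\item[\rm(i)] The sum of $\tau(H(\bt))$ over the $\bt$ with $H(\bt)$ not ordinary is $O(T^4/\cL)$.
\item[\rm(ii)] For each $n\le P^{1/100}$, there are $O(T^4\cL^{\eps-1}/n)$ points with $H(\bt)^\flat=n$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We discard the $O(T^3)$ points with $H(0,t_2,t_3,t_4)=0$ and apply Lemma \ref{moments} in $t_1$, first with $\cS=\emptyset$ and then with $\cS$ the set of primes in $(p_0,P_0]$. For $m=H(\bt)$, the means of $\tau(m)^s$ and $\tau(m/m^\flat)^s$ are then $\cL^{O_s(1)}$ and $\cL_2^{O_s(1)}$ respectively. Also, $m^\flat>P^{1/100}$ forces $\tau(m)\ge2^{\cL_2^2/100}$. So the proportion of non-ordinary values is smaller than any fixed power of $1/\cL$, and Cauchy's inequality gives (i).

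(ii) For $p>p_0$, Gauss sums and Hensel's lemma show that the condition $p\,\|\,H(\bt)$ has density $g(p)=1/p+O(1/p^2)$. For squarefree $k\le P^{1/50}$ composed of such primes, it holds for all $p\mid k$ at $g(k)T^4+O(k^2T^3)$ points. An upper bound sieve of level $P^{1/100}$ now bounds our count by
$$\ll T^4g(n)\prod_{p_0<p\le P_0,\ p\nmid n}\big(1-g(p)\big)+T^3P^{1/10}\ll\frac{T^4\cL_2^{O(1)}}{n\cL}.\qedhere$$
\end{proof}

\subsection{On Hooley's Delta function and an oscillating variant}

Put $\Delta(n;s):=\#\{d\mid n:\ s<\log d\le s+1\}$ and $\Delta(n):=\max_s\Delta(n;s)$. We recall from \cite[Chapters 6 and 7]{HT} that
\begin{equation}\label{HT}
\Delta(mn)\le\tau(m)\Delta(n)\quad(m,n\ge1),\qquad\sum_{n\le x}\Delta(n)\ll x(\log x)^\eps\quad(x\ge2).
\end{equation}
Together with Lemma \ref{transfer}, this gives
\begin{equation}\label{hooley}
\sum_{\bt\in[1,T]^4,\ H(\bt)\ne0}\Delta\big(H(\bt)\big)\ll T^4\cL^\eps .
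\end{equation}

Fix a Dirichlet character $\chi$, possibly principal, and a constant $C_0$. Define
$$\nabla(n,\chi):=\sup_\phi\Big|\sum_{d\mid n}\chi(d)\phi(\log d)\Big| ,$$
where $\phi$ runs over the $C^2$ functions supported in some interval of length $C_0$, with $|\phi''|\le1$ and $\int\phi=0$. Put $\delta:=10^{-3}$. Let $\mathcal N$ be the set of squarefree $n\le P$ such that
$$|\omega(n;t)-2\log\log t|\le3\delta\cL_2\qquad(3\le t\le P).$$

\begin{prop}\label{nabla}
We have $\displaystyle\sum_{n\in\mathcal N}\nabla(n,\chi)/n\ll\cL^{29/30}$.
\end{prop}

\begin{proof}
Put $\theta:=2\log2$. Let $n$ be a random squarefree integer, in which the primes $p\le P$ occur independently with probabilities $2/(p+2)$. Then $\PP(n)\asymp2^{\omega(n)}/(n\cL^2)$, so the sum to be estimated is
\begin{equation}\label{tilt}
\ll\cL^{2-\theta+3\delta}\,\E\big[\nabla(n,\chi)1_{\mathcal N}(n)\big].
\end{equation}
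Write $n=lm$, where $l$ collects the primes up to $P_1:=\exp(\cL^{1/4})$. Let $m_t$ be the part of $m$ made of primes $\le t$. If $n\in\mathcal N$, then
$$\tau(l)\le\cL^{\theta/4+3\delta},\qquad\log l\ll\cL^{1/4}\cL_2,\qquad\tau(m_t)\le\cL^{6\delta}\Big(\frac{\log t}{\log P_1}\Big)^\theta\quad(P_1\le t\le P).$$
With $Y:=\cL^{3\theta/4-1+6\delta}\ge1$, it follows that $m$ belongs to
$$\mathcal V:=\{m:\ \tau(m_t)\le Y\log t\text{ for }P_1\le t\le P\}.$$
This set is closed under taking divisors.

\emph{The small primes.} Put $\Psi(s):=\sum_{d\mid l}\chi(d)\phi(s+\log d)$. Then
$$\Big|\sum_{d\mid n}\chi(d)\phi(\log d)\Big|\le\sum_{d\mid m}|\Psi(\log d)|\le\Delta(m)\int\big(|\Psi|+|\Psi'|\big).$$
The function $\Psi$ is supported in an interval of length $\log l+C_0$, and $\widehat\phi(t)\ll\min(|t|,t^{-2})$. By Cauchy's inequality and Plancherel's formula, the last integral is $\ll\{(1+\log l)\tau(l)I(l)\}^{1/2}$, where
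$$I(l):=\int_\R\prod_{p\mid l}\big(1+{\rm Re}\,\chi(p)p^{it}\big)\frac{t^2\,dt}{1+t^4}.$$
The expectation of the product is
$$\prod_{p\le P_1}\Big(1+\frac{2\,{\rm Re}\,\chi(p)p^{it}}{p+2}\Big)\ll\Big|L\Big(1+\frac1{\log P_1}-it,\chi\Big)\Big|^2\ll t^{-2}+\log^2(2+|t|).$$
Hence $\E I(l)\ll1$. Since $l$ and $m$ are independent,
\begin{equation}\label{small}
\E\big[\nabla(n,\chi)1_{\mathcal N}(n)\big]\ll\cL^{(1+\theta)/8+2\delta}\,\E\big[\Delta(m)1_{\mathcal V}(m)\big].
\end{equation}

\emph{The large primes.} We use the induction on moments of Maier and Tenenbaum (see \cite{HT}). For fixed $k\ge1$, put
$$M_k(m):=\frac1{\tau(m)}\int\Delta(m;s)^k\,ds,\qquad E_k:=\max_{P_1\le t\le P}\E\big[M_k(m_t)1_{\mathcal V}(m_t)\big].$$
Thus $E_1\le1$. For $p\nmid r$ we have $\Delta(rp;s)=\Delta(r;s)+\Delta(r;s-\log p)$. Hence, for $k\ge2$,
$$M_k(rp)\le M_k(r)+2^kU(r,p),\quad U(r,p):=\frac1{\tau(r)}\sum_\pm\int\Delta(r;s)^{k-1}\Delta(r;s\pm\log p)\,ds .$$
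We insert the primes of $m_t$ in increasing order. Writing $m_{<p}$ for the part of $m$ made of primes less than $p$, we get
$$E_k\ll1+\sum_{P_1<p\le P}\frac1p\sum_{r\in\mathcal V}\PP(m_{<p}=r)\,U(r,p).$$
Cut the range of $p$ into $O(\cL_2)$ intervals $(t,t']$ with $t'\le t^2$. On such an interval, $\PP(m_{<p}=r)\ll\PP(m_{t'}=r)$. Moreover, for the integers $r$ which occur, Chebyshev's bound gives
$$\sum_{t<p\le t'}\frac{\Delta(r;s\pm\log p)}p\ll\frac{\tau(r)}{\log t}\ll Y .$$
Therefore $E_k\ll1+Y\cL_2E_{k-1}$, and so $E_k\ll(Y\cL_2)^{k-1}$.

If $\Delta(m)=\Delta(m;s_0)$, then $\Delta(m;s)+\Delta(m;s-1)\ge\Delta(m)$ for $s_0\le s\le s_0+1$. Thus $\Delta(m)^k\le2^k\tau(m)M_k(m)$. Since $\tau(m)\le Y\cL$ on $\mathcal V$, H\"older's inequality with $k$ large gives $\E[\Delta(m)1_{\mathcal V}(m)]\ll Y\cL^\delta$. Inserting this in \eqref{small} and \eqref{tilt}, we obtain the exponent $1-(\theta-1)/8+12\delta<29/30$.
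\end{proof}

We call $d\ge1$ \emph{normal} if $|\omega(d;t)-\log\log t|\le\delta\cL_2$ for $3\le t\le P$. There is an absolute $\gamma\in(0,\frac12)$ such that
\begin{equation}\label{normal}
\#\{d\le D:\ d\text{ is not normal}\}\ll D\cL^{-2\gamma}\qquad(D\ge P).
\end{equation}
To see this, apply the classical bound $\sum_{d\le D}y^{\omega(d;t)}\ll D(\log t)^{y-1}$ with $y=1\pm\delta/4$. It suffices to do so at $t=P$ and at the $O(\cL_2)$ points $t\le P$ where $\log\log t$ is a positive integer.

\section{Reduction of the problem}

\subsection{Restriction of one variable}

Let $A\ge480$ be a large absolute constant and let $B\ge2$ be fixed. Consider the disjoint intervals
$$I_1:=\big(\cL^{\gamma/(8B^2)},\cL^{\gamma/(8B)}\big],\qquad I_2:=\big(\cL^{\gamma/(8B)},\cL^{\gamma/8}\big],\qquad I_3:=\big(\cL^A,\cL^{AB}\big].$$
A \emph{block} of $I_i$ is an interval $(2^j,2^{j+1}]$ contained in $I_i$. Let $\cZ$ be the set of $z\ge1$ with the following property for $i=1,2,3$: some block of $I_i$ contains a prime factor of $z$, and the first such block contains only one, counted with multiplicity.

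By the sieve, the integers with no prime factor in the blocks of $I_i$ have proportion $O(1/B)$. Those with two prime factors in $(2^j,2^{j+1}]$ have proportion $O(j^{-2})$. So, for fixed $C$,
\begin{equation}\label{Z}
\#\{z\le CP:\ z\notin\cZ\}\ll P/B+o(P),
\end{equation}
where the implied constant is independent of $B$.

Fix $\phi_1,\phi_2\in C_c^\infty((0,\infty))$ and residues $y_0,z_0$ to a fixed modulus $M$. Put
$$F(\alpha):=\frac1P\sum_{y\equiv y_0\,(M)}\phi_1\Big(\frac yP\Big)e(b\alpha y^4),\qquad G(\alpha):=\frac1P\sum_{\substack{z\equiv z_0\,(M)\\z\in\cZ}}\phi_2\Big(\frac zP\Big)e(c\alpha z^4).$$
We say that a set of integers $\cE$ is \emph{sparse} if
$$\cE\subset(D,2D],\qquad P\le D\ll P^2,\qquad|\cE|\le P^2\cL^{-\gamma}.$$

\subsection{An inequality between box norms}

Let a finite abelian group $\Gamma$ act on a finite set $\Omega$. For functions $\lambda$ on $\Gamma$ and $g$ on $\Omega$, and for a character $\psi$ of $\Gamma$, put
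$$T_\lambda g(h):=\sum_u\lambda(u)g(u\cdot h),\qquad\widehat\lambda(\psi):=\sum_u\lambda(u)\psi(u).$$
Given $\mu,\nu\ge0$ on $\Gamma$, each of total mass at most $1$, define the box form
$$\Box_{\mu,\nu}(g):=\sum_{h\in\Omega}\sum_{k,k',l,l'\in\Gamma}\mu(k)\mu(k')\nu(l)\nu(l')\,g(kl\cdot h)\,\overline{g(kl'\cdot h)\,g(k'l\cdot h)}\,g(k'l'\cdot h).$$

\begin{lemma}\label{box}
The inner sum is non-negative for each $h$, and $\Box_{\mu,\nu}^{1/4}$ is a seminorm. Moreover:
\begin{itemize}
\item[\rm(i)] if $|\mu'|\le\mu$ and $|\nu'|\le\nu$, then $\|T_{\mu'}T_{\nu'}g\|_4^4\le\Box_{\mu,\nu}(g)\le\|g\|_4^4$;
\item[\rm(ii)] for every integer $\ell\ge1$, $\ \Box_{\mu,\nu}(g)\le\|g\|_4^{4(1-1/\ell^2)}\,\Box_{\mu^{*\ell},\nu^{*\ell}}(g)^{1/\ell^2}$;
\item[\rm(iii)] $\Box_{\mu,\nu}(T_\lambda g)\le\|\lambda\|_1^2\,\max_\psi|\widehat\lambda(\psi)|^2\ \Box_{\mu,\nu}(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
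The inner sum is the fourth power of the Schatten $4$-norm of the matrix
$$\mathcal M_h:=\big(\mu(k)^{1/2}g(kl\cdot h)\nu(l)^{1/2}\big)_{k,l}.$$
This proves the first two assertions. The operator norm of $\mathcal M_h$ is at least $|T_{\mu'}T_{\nu'}g(h)|$, which gives the left inequality in (i). The right one is H\"older's inequality.

For (ii), put $\xi_{l,l'}(h):=g(l\cdot h)\overline{g(l'\cdot h)}$. Then
$$\Box_{\mu,\nu}(g)=\sum_{l,l'}\nu(l)\nu(l')\|T_\mu\xi_{l,l'}\|_2^2,\qquad\|\xi_{l,l'}\|_2^2\le\|g\|_4^4 .$$
As $\Gamma$ is abelian, $T_\mu$ is a normal operator. Diagonalising it, we get $\|T_\mu\xi\|_2\le\|\xi\|_2^{1-1/\ell}\|T_\mu^\ell\xi\|_2^{1/\ell}$. H\"older's inequality in $l,l'$ then yields
$$\Box_{\mu,\nu}(g)\le\|g\|_4^{4(1-1/\ell)}\,\Box_{\mu^{*\ell},\nu}(g)^{1/\ell}.$$
Since $\Box_{\mu,\nu}=\Box_{\nu,\mu}$, we may apply this once more to replace $\nu$ by $\nu^{*\ell}$.

For (iii), note that passing from $g$ to $T_\lambda g$ replaces $\mathcal M_h$ by $\sum_u\lambda(u)\mathcal M_{u\cdot h}$. Regard this as a linear map on all block diagonal matrices $\bigoplus_h\mathcal M_h$. Its norm is at most $\max|\widehat\lambda|$ for the Hilbert--Schmidt norm, and at most $\|\lambda\|_1$ for the operator norm. By the non-commutative Riesz--Thorin theorem \cite[\S2]{PX}, its norm for the Schatten $4$-norm is at most the geometric mean of these two numbers.
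\end{proof}

\subsection{Weyl sums over sparse sets of moduli}

Let $\Omega_d$ be the set of $h\bmod d$ for which $h/d$ has reduced denominator greater than $P^{1/2}$.

\begin{prop}\label{fourth}
There is $\eta=\eta(B)>0$ such that, uniformly for sparse $\cE$,
$$\sum_{d\in\cE}\frac1d\sum_{h\in\Omega_d}|G(h/d)|^4\ll\cL^{-\eta}.$$
\end{prop}

\begin{proof}
Put $H(\bt):=t_1^4-t_2^4-t_3^4+t_4^4$. Suppose that $P^{1/2}\le T\le P^2$, that $|\xi_d(t)|\le1$, and that $a'\ne0$ has boundedly many prime factors, counted with multiplicity. Orthogonality, Lemma \ref{paucity}, \eqref{HT} and \eqref{hooley} give
\begin{equation}\label{trivial}
\begin{split}
\sum_{d\in\cE}\frac1d\sum_{h\bmod d}\Big|\frac1T\sum_{t\le T}\xi_d(t)e\Big(\frac{a'ht^4}d\Big)\Big|^4&\le\frac1{T^4}\sum_{\bt\in[1,T]^4}\#\{d\in\cE:\ d\mid a'H(\bt)\}\\
&\ll|\cE|T^{-2}+\cL^\eps .
\end{split}
\end{equation}

\emph{Step 1: separation of variables.} Sort the $z\in\cZ$ according to the three first blocks $(K_i,2K_i]$ occurring in the definition of $\cZ$. There are $O(\cL_2^3)$ choices. For each of them, $z=p_1p_2p_3t$ uniquely, where $p_i\in(K_i,2K_i]$, and $t$ has no prime factor in these blocks or in earlier blocks of the $I_i$. We may assume that $t\le T:=CP/(K_1K_2K_3)$ for a suitable constant $C$.

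We now fix the $p_i$ modulo $M$ and apply Mellin inversion to $\phi_2$. By Minkowski's inequality, it suffices to prove the proposition for sums
$$G^*(\alpha):=\frac1{K_1K_2K_3T}\sum_{p_1,p_2,p_3}\sum_{t\le T}\alpha_1(p_1)\alpha_2(p_2)\alpha_3(p_3)\beta(t)\,e\big(c\alpha(p_1p_2p_3t)^4\big).$$
The coefficients have modulus at most $1$, and $\beta(t)=0$ if $t$ has a prime factor in one of the three blocks.

\emph{Step 2: exceptional moduli.} Put $K:=K_3$ and $\sigma:=1/240$. Call a primitive character $\psi$ \emph{exceptional} if its conductor lies in $(K^{1/2},2D]$ and
$$\Big|\frac1K\sum_{K<p\le2K}\alpha_3(p)\psi(p)\Big|>K^{-\sigma}.$$
For $K^{1/2}\le V\le P^3$, let $j:=\lceil2\log V/\log K\rceil$. Then $2j\le\cL^2\le K^\sigma$. We apply the large sieve to the $j$-th power of the sum above. It shows that the number of exceptional characters of conductor at most $V$ is
$$\ll K^{2\sigma j}\big(V^2+(2K)^j\big)j!\,K^{-j}\ll K^{3\sigma j}\le(KV^2)^{3\sigma}\le V^{1/20}.$$
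Hence the sum of $r^{-1/10}$ over exceptional conductors $r$ is $O(K^{-1/40})$.

Call $d$ \emph{bad} if it is divisible by an exceptional conductor or if $\omega(d)>\cL_2^2$. We bound the contribution of bad $d\in\cE$ by the first inequality in \eqref{trivial}, with sums of length $8CP$. The zeros of $H$ contribute $O(\cL^{-\gamma})$. By Lemmas \ref{cong} and \ref{moments}, the proportion of $\bt$ for which $cH(\bt)$ is non-zero and has a bad divisor is $O(K^{-1/40})$. By Cauchy's inequality and Lemma \ref{moments}, these $\bt$ contribute $O(\cL^{C(2)/2}K^{-1/80})$. This is $O(1/\cL)$ if $A$ is large enough. So we may assume that $\cE$ has no bad element.

\emph{Step 3: primes dividing the modulus.} Group the terms of $G^*(h/d)$ with $(p_1p_2p_3,d)>1$ according to the least $p=p_i$ dividing $d$. There are at most $\cL_2^2$ groups. Each is $8/p$ times a sum as in \eqref{trivial}, of length $8CP/p$, with $a'=cp^4$. By H\"older's inequality, the fourth moment of all these terms together is
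$$\ll\cL_2^6\sum_{p>K_1}p^{-4}\big(p^2+\cL^\eps\big)\ll\cL^{2\eps}K_1^{-1},$$
which is acceptable.

Let $\Gamma=(\Z/d\Z)^\times$ act on $\Omega_d$ by $u\cdot h=u^4h$. Let $\mu$ and $\nu$ give mass $1/K_1$ and $1/K_2$ to each prime $p\nmid d$ of the first and second block respectively. Let $\lambda$ give mass $\alpha_3(p)/K$ to each prime $p\nmid d$ of the third block. The remaining part of $G^*(h/d)$ is $T_{\alpha_1\mu}T_{\alpha_2\nu}T_\lambda g(h)$, where
$$g(h):=\frac1T\sum_{t\le T}\beta(t)e(cht^4/d).$$
Now $T_\lambda g$ is twice a sum as in \eqref{trivial}, of length $2KT\gg P\cL^{-\gamma/4}$. Hence $\sum_{d\in\cE}d^{-1}\|T_\lambda g\|_4^4\ll\cL^\eps$.

Choose $\ell=\ell(B)$ so that $K_1^\ell\ge(K_1K_2K_3)^2$ for all choices of blocks, and write $\Box:=\Box_{\mu^{*\ell},\nu^{*\ell}}$. By Lemma \ref{box} (i), (ii) and H\"older's inequality in $d$, the remaining part has fourth moment
$$\ll\cL^\eps\Big(\sum_{d\in\cE}\frac{\Box(T_\lambda g)}d\Big)^{1/\ell^2}.$$
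It therefore suffices to prove that
\begin{equation}\label{goal}
\sum_{d\in\cE}d^{-1}\,\Box(T_\lambda g)\ll1/\cL .
\end{equation}

\emph{Step 4: the gain from the large prime.} Write $\lambda=\lambda_0+\lambda_1$, where $\widehat\lambda_0$ is the restriction of $\widehat\lambda$ to the characters of conductor at most $K^{1/2}$. Omitting the primes $p\mid d$ changes a normalised character sum by at most $\cL_2^2/K$. So Cauchy's inequality and the large sieve give
$$\|\lambda_0\|_1^2\le\sum_\psi|\widehat\lambda_0(\psi)|^2\ll1 .$$
Thus $\|\lambda_1\|_1\ll1$. As $d$ is not bad, we also have $\max|\widehat\lambda_1|\ll K^{-\sigma}$. By Lemma \ref{box} (iii),
\begin{equation}\label{gain}
\Box(T_{\lambda_1}g)\ll K^{-2\sigma}\,\Box(g).
\end{equation}

Next, let $h/d$ have reduced denominator $q=q_1q_2$. If $r_i\mid q_i$, then at most $T/(r_1r_2^{1/4})$ integers $t\le T$ satisfy $r_1r_2\mid t^4$. As $\lambda_0$ involves at most $K$ characters, \eqref{gauss} gives
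$$T_{\lambda_0}g(h)\ll\frac{Kq^{\eps-1/2}}T\sum_{t\le T}(q,t^4)^{1/2}\ll Kq^{2\eps}\kappa(q).$$
Since $\sum_{d\in\cE,\,q\mid d}1/d\le2/q$, Lemma \ref{box} (i) and \eqref{kappa} show that
\begin{equation}\label{low}
\sum_{d\in\cE}d^{-1}\,\Box(T_{\lambda_0}g)\ll K^4\sum_{q>P^{1/2}}q^{8\eps}\kappa(q)^4\ll P^{-1/8}.
\end{equation}

\emph{Step 5: the box form of $g$.} By positivity, we may extend the sum defining $\Box(g)$ to all $h\bmod d$. Orthogonality then gives
$$\sum_{d\in\cE}\frac{\Box(g)}d\le\frac1{(K_1K_2)^{2\ell}T^4}\sum_{k,k',l,l'}\ \sum_{\bt\in[1,T]^4}\#\{d\in\cE:\ d\mid cH(klt_1,kl't_2,k'lt_3,k'l't_4)\}.$$
Here $k,k'$ run over the products of ordered $\ell$-tuples of primes from the first block, and $l,l'$ do the same for the second block. By Lemma \ref{moments}, the non-zero values of $H$ contribute $O(\cL^{C(1)})$. The exponent $C(1)$ does not depend on $\ell$ or $A$.

For the zero values we apply Lemma \ref{paucity} to $H$, in a box of side $T\cL^{O(1)}$. Given $k,k',l,l'$, all but $O(T^{19/10})$ of the zeros satisfy either $lt_1=l't_2$ and $l't_4=lt_3$, or $kt_1=k't_3$ and $k't_4=kt_2$. The number of such $\bt$ is at most
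$$T^2\big\{(l,l')^2/l^2+(k,k')^2/k^2\big\}.$$
The pairs $k,k'$ whose greatest common divisor has $j$ prime factors have total weight $O(K_1^{-j})$, and for them $(k,k')/k\le K_1^{j-\ell}$. The same holds for $l,l'$, with $K_2\ge K_1$. So the zero values contribute
$$\ll|\cE|\big(T^{-2}K_1^{-\ell}+T^{-21/10}\big)\ll1,$$
by the choice of $\ell$. With \eqref{gain} and \eqref{low}, this bounds the left side of \eqref{goal} by $O(\cL^{C(1)-2\sigma A}+P^{-1/8})$. For $A$ large enough, \eqref{goal} follows.
\end{proof}

\begin{cor}\label{level}
Let $\cE$ be sparse and $R\ge1$. Write $q$ for the reduced denominator of $h/d$. Then
$$\sum_{d\in\cE}\frac1d\sum_{\substack{h\bmod d\\q\ge R}}|F(h/d)G(h/d)|^2\le C_1\min\Big(\frac1R,\frac{|\cE|}D\Big)^{1/20}+O(\cL^{-\eta/3}),$$
where $C_1$ is independent of $B$ and $R$.
\end{cor}

\begin{proof}
The terms with $q>P^{1/2}$ are $O(\cL^{-\eta/3})$, by Cauchy's inequality, Proposition \ref{fourth}, and \eqref{trivial} applied to $F$.

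Let $q\le P^{1/2}$. Splitting the sum $F$ into residue classes and using \eqref{hua}, we get $F(h/q)\ll q^\eps\kappa(q)+q/P\ll q^\eps\kappa(q)$ for $(h,q)=1$. Orthogonality and Lemma \ref{cong} give $\sum_{h\bmod q}|G(h/q)|^2\ll q^{9/10}$. Finally, for $q\ge R$,
$$\sum_{d\in\cE,\ q\mid d}\frac1d\ll\min\Big(\frac1q,\frac{|\cE|}D\Big)\le q^{-19/20}\min\Big(\frac1R,\frac{|\cE|}D\Big)^{1/20}.$$
None of these three bounds depends on $B$, and the sum over $q$ converges by \eqref{kappa}.
\end{proof}

\subsection{A variance estimate}

We consider fixed weights $W$ and $\Theta$ with the following properties:
\begin{itemize}
\item[(W1)] $W\in C_c^\infty((0,\infty)^3)$ and $0\le W\le1$;
\item[(W2)] $by^4+cz^4\ne0$ on the support of $W$;
\item[(W3)] $\Theta:\Z^3\to[0,1]$ is periodic.
\end{itemize}
Let $\rho\in C_c^\infty(\R)$ be the density of the image of $W(\bx)\,d\bx$ under $f$. Let $\mathfrak m$ be the product of $\int W$ and the mean value of $\Theta$. When $Q=R!$ is a period of $\Theta$, put
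$$r(n):=\sum_{\substack{f(x,y,z)=n\\z\in\cZ}}W\Big(\frac x{P^2},\frac yP,\frac zP\Big)\Theta(x,y,z),\qquad\mathfrak S_Q(n):=\frac1{Q^2}\sum_{\substack{\bx\bmod Q\\f(\bx)\equiv n\,(Q)}}\Theta(\bx).$$

\begin{prop}\label{variance}
Under {\rm(W1), (W2)} and {\rm(W3)},
$$\limsup_{R\to\infty}\ \limsup_{B\to\infty}\ \limsup_{P\to\infty}\ \frac1{P^4}\sum_{n\in\Z}\Big(r(n)-\rho(n/P^4)\mathfrak S_Q(n)\Big)^2\le2\mathfrak m .$$
\end{prop}

\section{Proof of Proposition \ref{variance} and Theorem \ref{thm1}}

\begin{proof}[Proof of Proposition \ref{variance}]
Put
$$\mathfrak M:=\Big(\int\rho^2\Big)\frac1Q\sum_{n\bmod Q}\mathfrak S_Q(n)^2 .$$
Riemann sums in residue classes modulo $Q$, together with \eqref{Z}, give
\begin{align*}
\sum_n\rho(n/P^4)^2\mathfrak S_Q(n)^2&=(\mathfrak M+o(1))P^4,\\
\sum_nr(n)\rho(n/P^4)\mathfrak S_Q(n)&=(\mathfrak M+O_Q(1/B)+o(1))P^4 .
\end{align*}
So it suffices to show that, for every $\eps_0>0$ and every fixed $B$ and $R$,
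\begin{equation}\label{second}
\sum_nr(n)^2\le\big(\mathfrak M+2\mathfrak m+O(\eps_0)+O_{\eps_0}(R^{-1/20})+o(1)\big)P^4,
\end{equation}
with implied constants independent of $B$ and $R$.

Write $\by=(y_1,z_1,y_2,z_2)$ and $m(\by):=b(y_2^4-y_1^4)+c(z_2^4-z_1^4)$. With $d_1=x_1-x_2$ and $d_2=x_1+x_2$, the equation $f(\bx_1)=f(\bx_2)$ becomes
$$ad_1d_2=m(\by).$$
Suppose that $m(\by)=0$. By Lemma \ref{paucity} and (W2), apart from $O(P^{9/5})$ points $\by$, each pair $(y_1,z_1)$ allows at most two pairs $(y_2,z_2)$. These solutions therefore contribute at most $2\sum_nr(n)+o(P^4)\le(2\mathfrak m+o(1))P^4$.

For the other solutions, put $u':=m(\by)/(au)$ and
\begin{align*}
\Phi(u,\by)&:=W\Big(\frac{u+u'}2,y_1,z_1\Big)W\Big(\frac{u-u'}2,y_2,z_2\Big),\\
\Xi(d_1,d_2,\by)&:=\Theta\Big(\frac{d_2+d_1}2,y_1,z_1\Big)\Theta\Big(\frac{d_2-d_1}2,y_2,z_2\Big),
\end{align*}
where $\Xi:=0$ if $d_1\not\equiv d_2\pmod2$. Then $\Phi\in C_c^\infty((0,\infty)^5)$. The function $\Xi$ has a fixed period $M$, and we may assume that $M\mid Q$. For $j\ge0$, define
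$$N_j(\by):=\sum_{\substack{ad_1d_2=m(\by)\\d_2>0}}\Phi\Big(\frac{2^jd_2}{P^2},\frac{\by}P\Big)\Xi(d_1,d_2,\by).$$
We must estimate $\sum N_0(\by)$, over the $\by$ with coordinates $\asymp P$, with $z_1,z_2\in\cZ$ and with $m(\by)\ne0$. Call $\by$ \emph{rich} if $|m(\by)/a|$ is a product of two normal integers.

\medskip
\emph{The points which are not rich.} There are $O(P^4\cL^{-C})$ points $\by$ with $|m(\by)|\le P^4\cL^{-C}$. If $C$ is a large constant, they contribute $o(P^4)$, by Cauchy's inequality and Lemma \ref{moments}.

For the remaining points which are not rich, every term of $N_0(\by)$ has $|d_1|$ or $d_2$ equal to a non-normal divisor $d$ of $m(\by)$, with $P^2\cL^{-C}\ll d\ll P^2$. This range is covered by $O(\cL_2)$ intervals $(D,2D]$. By \eqref{normal}, the non-normal integers in each interval form a sparse set $\cE$ with $|\cE|/D\ll\cL^{-2\gamma}$. Take smooth majorants for $\phi_1,\phi_2$, and no congruence conditions. Corollary \ref{level} with $R=1$ gives
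$$\sum_{d\in\cE}\#\{\by:\ d\mid m(\by)\}\le P^4\sum_{d\in\cE}\frac1d\sum_{h\bmod d}|F(h/d)G(h/d)|^2\ll P^4\big(\cL^{-\gamma/10}+\cL^{-\eta/3}\big).$$
So the points which are not rich contribute $o(P^4)$.

\medskip
\emph{The rich points.} We use Lemma \ref{transfer} for the form $m(\by)$, with $p_0>|a|M$ and $\eps=10^{-4}$. The points with $m=m(\by)$ not ordinary contribute $o(P^4)$. Suppose that $m$ is ordinary and that $|m/a|=e_1e_2$, with $e_1,e_2$ normal. Put $n:=m^\flat$. Then
$$\omega(n;t)\le\omega(e_1;t)+\omega(e_2;t)\le\omega(n;t)+2\omega(m/n),$$
and $2\omega(m/n)\le\delta\cL_2$. Hence $n\in\mathcal N$.

The difference $N_j(\by)-N_{j+1}(\by)$ equals $\sum\Xi(d_1,d_2,\by)\phi(\log d_2)$, where
$$\phi(s):=\Phi(2^j\exp(s)/P^2,\by/P)-\Phi(2^{j+1}\exp(s)/P^2,\by/P).$$
This function has integral zero. Its second derivative and the length of its support are bounded, uniformly in $j$ and $\by$. Write $d_2=d'd''$ with $d'\mid n$ and $d''\mid m/(an)$. For given $d''$, the value of $\Xi$ depends only on the class of $d'$ in $(\Z/M\Z)^\times$. Expanding it in characters, we get
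$$N_j(\by)-N_{j+1}(\by)\ll\tau(m/n)\sum_{\chi\bmod M}\nabla(n,\chi).$$
Choose $j_0$ with $2^{j_0}\asymp\cL$. By Lemma \ref{transfer} (ii) and Proposition \ref{nabla}, the sum of $|N_0(\by)-N_{j_0}(\by)|$ over these points is
$$\ll\cL_2\,\cL^{2\eps-1}P^4\sum_{\chi\bmod M}\sum_{n\in\mathcal N}\frac{\nabla(n,\chi)}n=o(P^4).$$
As $N_{j_0}\ge0$, we may restore all the other points. Thus
\begin{equation}\label{shift}
\sum_{\by}N_0(\by)\le\sum_{\by}N_{j_0}(\by)+o(P^4).
\end{equation}

\medskip
\emph{The shifted sum.} Choose $\Phi^+\ge\Phi$ with $\int(\Phi^+-\Phi)\,u^{-1}du\,d\by\le\eps_0$, such that $\Phi^+$ is a finite sum of products of five non-negative functions in $C_c^\infty((0,\infty))$. Put $d:=|a|Md_2$. The sum on the right of \eqref{shift} is at most
$$\sum_{d_2\ge1}\ \sum_{s\bmod M}\ \sum_{\substack{\by\\z_1,z_2\in\cZ}}\Phi^+\Big(\frac{2^{j_0}d_2}{P^2},\frac{\by}P\Big)\Xi(s,d_2,\by)\,\frac1d\sum_{h\bmod d}e\Big(\frac{h(m(\by)-asd_2)}d\Big).$$
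The moduli $d\asymp P^2/\cL$ form boundedly many sparse sets. If the reduced denominator of $h/d$ does not divide $Q$, then it exceeds $R$. After splitting $\by$ into classes modulo $M$, the sum over $\by$ is $P^4$ times a bounded linear combination of products $\overline{F_1G_1}F_2G_2$ evaluated at $h/d$. Here $F_i$ and $G_i$ are sums of the same type as $F$ and $G$. By Corollary \ref{level}, these frequencies contribute $(O_{\eps_0}(R^{-1/20})+o(1))P^4$.

For the other frequencies we use the identity
$$\frac1d\sum_{\substack{h\bmod d\\d\mid hQ}}e\Big(\frac{h(m-asd_2)}d\Big)=\frac{\#\{d_1\bmod Q:\ d_1\equiv s\ (M),\ ad_1d_2\equiv m\ (Q)\}}{|a|d_2}.$$
Both sides equal $(d,Q)/d$ if $(d,Q)\mid m-asd_2$, and vanish otherwise. As this is non-negative, we may drop the condition $z_1,z_2\in\cZ$. So these frequencies contribute at most
$$P^4\Big(\frac1{|a|}\int\Phi^+\,\frac{du}u\,d\by\Big)\Big(\frac1{Q^5}\sum_{\substack{d_1,d_2,\by\bmod Q\\ad_1d_2\equiv m(\by)\,(Q)}}\Xi(d_1,d_2,\by)\Big)+o(P^4).$$
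We now return to the variables $x_1,x_2$. Over $\R$ we have $dx_1\,dx_2=\frac12du\,du'$, so the first bracket is $2\int\rho^2+O(\eps_0)$. Over $\widehat\Z$, the map $(x_1,x_2)\mapsto(d_1,d_2)$ is an isomorphism onto a subgroup of index $2$. So the second bracket is $\frac1{2Q}\sum_{n\bmod Q}\mathfrak S_Q(n)^2$. This is bounded independently of $Q$, by Lemma \ref{local} with $v=\infty$. The product of the brackets is therefore $\mathfrak M+O(\eps_0)$, and \eqref{second} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
It suffices to treat the ranges $X/2\le\pm n\le X$, for a sign which $f$ takes on $\R^3$. Put $t\circ(x,y,z):=(t^2x,ty,tz)$. This map multiplies $f$ by $t^4$, and it multiplies volumes in $\Q_v^3$ by $|t|_v^4$. For a large integer $J$, we superpose $J$ dilates of a neighbourhood of a zero of $f$. The constants $c_0,c_1,c_2,C_2>0$ below do not depend on $J$.

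Suppose first that $v=\infty$. By (H), $f$ has a zero $\bx_0\in(0,\infty)^3$, and $by^4+cz^4\ne0$ there. Let $W_0$ be a bump function at $\bx_0$ satisfying (W1) and (W2), with support so small that the functions $W_0(2^{-j}\circ\bx)$ have disjoint supports. Its density $\rho_0$ is at least $c_0$ on some interval $[-t_0,t_0]$. Take $\phi_0\in C_c^\infty(\R)$ with values in $[0,1]$, equal to $1$ on this interval. Put
$$W(\bx):=\phi_0\big(f(\bx)\big)\sum_{0\le j<J}W_0(2^{-j}\circ\bx),\qquad\Theta:=1,\qquad w:=1,\qquad P^4:=X/t_0 .$$
Then $\rho(t)=\phi_0(t)\sum_{j<J}\rho_0(16^{-j}t)$. So $\rho\ge c_0J$ on $[-t_0,t_0]$, while $\mathfrak m=\int\rho\ll J$ and $\mathfrak S_Q=s_Q$.

Suppose next that $v=p$ is finite. Let $U\subset\Z_p^3$ be a small ball around a non-trivial zero of $f$. The sets $p^j\circ U$ are disjoint. The image under $f$ of the Haar measure on $U$ is supported on a ball $p^s\Z_p$, where it has constant density $c_0$. For $p^j\circ U$ we get the same density on $p^{s+4j}\Z_p$. Put $w:=p^{s+J}$ and $P^4:=w^4X$, and let $\Theta$ be the indicator function of
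$$\Big\{\bx\in\bigcup_{0\le j<J}p^j\circ U:\ w^4\mid f(\bx)\Big\}.$$
Choose $W$ independent of $J$, satisfying (W1) and (W2), with $\rho\ge c_1$ on $\pm[\frac12,1]$. Then $\mathfrak m\ll Jw^{-4}$. Since $w$ is a unit modulo $Q'$, we have $\mathfrak S_Q(w^4n)=c_0Js_Q(n)$ for large $R$.

In both cases, put $\mathcal R(n):=\rho(w^4n/P^4)\mathfrak S_Q(w^4n)$. Choose $R$, then $B$, then $X$ large enough. We have $\mathcal R(n)\ge c_2Js_Q(n)$ in our range, and Proposition \ref{variance} gives
$$\sum_{X/2\le\pm n\le X}\big(r(w^4n)-\mathcal R(n)\big)^2\le C_2JX .$$
Let $\eps>0$ and $J\ge2N/(c_2\eps)$. It follows that at most $4C_2X/(c_2^2\eps^2J)$ integers $n$ in the range satisfy both $s_Q(n)\ge\eps$ and $r(w^4n)<N$.

If $r(w^4n)\ge N$, then $f(\bx)=w^4n$ has at least $N$ solutions in positive integers. The points $w^{-1}\circ\bx$ are then solutions of \eqref{main} in $O_v^3$. On the other hand, every $n\in\mathcal A_v$ has $s_Q(n)>0$. By Lemma \ref{local}, the periodic sets $\{s_Q\ge\eps\}\subset\{s_Q>0\}$ have densities as close as we please to $\mathfrak d_v$, provided that $\eps$ is small and $R$ is large. We take $\eps$ small first, and then $J$ large. This proves both assertions.
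\end{proof}

\section{Geometric consequences}

\subsection{The surfaces $S_n$}

We prove Theorem \ref{thm2}. For $p\nmid2abc$, Gauss sums show that $f\equiv n\pmod p$ has $p^2+O(p^{3/2})$ solutions, uniformly in $n$. Every non-zero solution is non-singular. By Hensel's lemma, every large prime $p$ therefore satisfies (H) and $f(\Z_p^3)=\Z_p$. Fix one such prime $v$. Then $S_n$ is everywhere locally soluble for all non-zero $n\in\mathcal A_v$, which proves the first assertion.

Suppose now that $S_n$ is everywhere locally soluble. As $S_n$ is smooth, it has local points off the curve $w=0$. So $n\in f(\R^3)$, and $n\in f(\Q_p^3)$ for all $p$.

Let $p$ be one of the finitely many primes with $f(\Z_p^3)\ne\Z_p$. In each class of the finite group $\Q_p^\times/\Q_p^{\times4}$ which meets $f(\Q_p^3)$, choose an element $n_0\in f(\Z_p^3)$. If $w_0$ is divisible by a high enough power of $p$, then every integer $n$ in that class satisfies $w_0^4n=u^4n_0$ with $u\in\Z_p$. Hence there is a single integer $w_0\ge1$ such that $w_0^4n\in\mathcal A_v$ whenever $S_n$ is everywhere locally soluble.

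We apply Theorem \ref{thm1} with $N=127$, up to $w_0^4X$. All but $o(X)$ of the surfaces in question then have $127$ distinct rational points $(x:y:z:w_0)$ off the ramification curve $x=0$. We use two results of Salgado, Testa and V\'arilly-Alvarado \cite{STV} on a del Pezzo surface of degree $2$:
\begin{itemize}
\item at most $126$ of its points lie on four exceptional curves;
\item it is unirational if it has a rational point which lies neither on four exceptional curves nor on the ramification curve.
\end{itemize}
One of our $127$ points satisfies the second condition. This completes the proof.\qed

\subsection{The affine surfaces $y^4+z^4-x^2=n$}\label{example}

\begin{cor}
The equation $y^4+z^4-x^2=n$ is soluble in integers for almost every $n\not\equiv3,4,5,6,10,11\pmod{16}$, and for no $n$ in these six classes. The integers represented have density $5/8$.
\end{cor}

\begin{proof}
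By Theorem \ref{thm1}, it suffices to determine $\mathcal A_\infty$.

Let $p$ be odd. If $p\mid n$, then $(x,y,z)=(1,1,0)$ is a non-singular solution modulo $p$. If $p\nmid n$, every solution modulo $p$ is non-singular. One exists with $z=0$ if $p\equiv3\pmod4$, since squares are then fourth powers. The same is true for $p\ge13$, by the Hasse bound. The case $p=5$ is checked directly.

Modulo $16$ we have $y^4+z^4\in\{0,1,2\}$ and $x^2\in\{0,1,4,9\}$, which excludes the six classes. The fourth powers of the units of $\Z_2$ fill $1+16\Z_2$. So taking $y$ odd gives every $2$-adic integer congruent to $0,1,2,8,9,13$ or $14$. Taking $x$ odd and $y=z=0$ gives the classes $7$ and $15$. Taking $x\in2\Z_2^\times$, $y\in\{0,2\}$ and $z=0$ gives the class $12$.
\end{proof}

\end{document}
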